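# Unstable standing waves radiate: a one-pass theorem for the NLS and irreversible symmetry breaking at a δ′ interaction

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study solutions that leave an unstable standing wave of a focusing Schrödinger equation with a localized inhomogeneity. The inhomogeneity is an attractive δ′ interaction on the line, or any exponentially decaying potential in $\mathbb R^d$. Every energy-subcritical power is allowed, and neither symmetry nor smallness is assumed.

We prove that a bounded solution leaving a standing wave along a growing mode sends positive mass to infinity, at positive speed, in every direction. A one-pass theorem follows for every nondegenerate standing wave with Grillakis–Shatah–Strauss index $n-p=1$. We also show that two distinct exponentially localized solutions never approach each other exponentially.

For the δ′ interaction, at every mass-subcritical power and every frequency beyond the pitchfork bifurcation, symmetry breaking is irreversible. A solution ejected from the odd state favours one side of the defect for all later times.

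## 1. Introduction

We ask what becomes of a solution of
$$i\partial_t\psi=H\psi-|\psi|^{2\mu}\psi \tag{1.1}$$
after it has been ejected from an unstable standing wave. The motivating example is the attractive δ′ interaction $H=H_\gamma$, $\gamma>0$, which acts as $-d^2/dx^2$ off the origin, with
$$\psi'(0+)=\psi'(0-),\qquad \psi(0+)-\psi(0-)=-\gamma\psi'(0+). \tag{1.2}$$
Adami and Noja [1] proved that the ground state is odd for frequencies $4/\gamma^2<\omega\le\omega^*:=4(\mu+1)/(\gamma^2\mu)$. For $\omega>\omega^*$ there are two asymmetric ground states, and the odd state is unstable. This leaves open whether the evolution breaks the symmetry. A solution starting near the odd state might settle on one side of the defect, or it might pass from side to side forever.

Finite-dimensional reductions predict both behaviours. Near such a pitchfork [13] the reduced dynamics is a Duffing oscillator. The symmetric state has two homoclinic loops, and the orbits just outside them tunnel periodically between the wells. For double-well potentials, reduced orbits are shadowed by solutions of (1.1) over long but finite times [4, 6, 14, 18]. Marzuola and Weinstein [14] expected radiation to change the picture on infinite time scales. This is hard to detect by expansion, because near the bifurcation the radiation should be smaller than any power of the distance to the bifurcation point.

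A statement that an ejected solution cannot return is called a one-pass theorem, after Nakanishi and Schlag [17]. Their theorem concerns the ground state of the cubic equation in $\mathbb R^3$. Nakanishi [16] treated a potential, for radial solutions of small mass; see [9] for a recent result on the Zakharov system. These proofs use a virial functional that has a sign along the excursion. No such sign is available for a general potential, or for an excursion that stays near stable ground states.

Here we prove a one-pass theorem that needs no such sign. Our results are the following.

- A bounded solution that leaves a standing wave along a growing mode radiates in every direction (Theorem 4.1). In particular it is neither homoclinic nor heteroclinic.
- Two exponentially localized solutions that approach each other exponentially coincide (Theorem 4.2).
- Near a nondegenerate standing wave of index $n-p=1$, an ejected bounded solution loses a definite amount of mass and never returns (Theorem 5.1).
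- For the δ′ interaction with $0<\mu<2$ and any $\omega>\omega^*$, solutions with mass close to that of the odd state, and energy at most slightly above it, change side at most once. Data near the odd state fall into nine nonempty classes (Theorem 6.1).

Boundedness is automatic when $\mu<2/d$.

The mechanism is easiest to see for the free equation on a half-line. If nothing escapes to infinity, the boundary value has time-frequencies of one sign only, so it cannot decay exponentially as $t\to-\infty$. This is the Paley–Wiener argument used by Khalfin [12] for decay laws. Two tools make it work for large nonlinear solutions.

The first is a first moment of the mass beyond a moving hyperplane, maximized over the speed of the hyperplane with a penalty. The maximum selects a hyperplane that carries little mass, and this makes the functional almost convex in time. The construction is inspired by Graf's maximum over cluster decompositions [7] and by Nakanishi's weights depending on $x/t$ [15]. A different multiplier adapted to the mass distribution appears in [19].

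The second is the Faddeev Green function of the time-dependent Schrödinger operator, familiar from inverse scattering [5]. It underlies the weighted estimates of Kenig, Ponce and Vega [11]; see also [10]. We use its holomorphic dependence on a complex momentum, which yields exponential decay without assuming any at $t=+\infty$.

Section 2 fixes the setting. Section 3 treats the transport of mass, and Section 4 proves the radiation and rigidity theorems. Section 5 contains the one-pass theorem, and Section 6 applies it to the δ′ interaction.

### 1.1 Notation

- We write $x=(x_1,x')$, and $\Delta'$ for the Laplacian in $x'$. Also $y_+=\max(y,0)$.
- The $L^2$ norm and product are $\|\cdot\|$ and $(\cdot,\cdot)$. Quadratic forms are written $\langle L f,f\rangle$.
- We set $r=2\mu+2$ and $2/q=d(1/2-1/r)$. The space $L^qL^r$ is $L^q_tL^r_x$.
- The symbol $\lesssim$ means inequality up to a constant. The constants $c,C>0$ may change from line to line.

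## 2. Preliminaries

### 2.1 The equation

We treat two settings together.

**(A)** $d=1$, $H=H_\gamma$ and $Q=H^1(\mathbb R^-)\oplus H^1(\mathbb R^+)$, with form $\|\psi'\|^2-\gamma^{-1}|\psi(0+)-\psi(0-)|^2$. Here we put $V=0$.

**(B)** $d\ge1$, $H=-\Delta+V$ and $Q=H^1(\mathbb R^d)$, where $V\in C^1$ is real and $|V|+|\nabla V|\lesssim e^{-c|x|}$.

In both cases $\mu>0$ and $(d-2)\mu<2$, so that $2<q<\infty$.

We use the standard Cauchy theory ([3, Chapters 3–4] and [1, Section 3]). Equation (1.1) is locally well posed in $Q$, with continuous dependence on the data, and solutions continue as long as they stay bounded in $Q$. Uniqueness holds among weak solutions in $L^\infty_tQ$. Hence a bounded sequence of solutions has a subsequence converging weakly, at each time, to a solution. The quantities
$$M(\psi)=\|\psi\|^2,\qquad E(\psi)=\tfrac12\langle H\psi,\psi\rangle-\tfrac1r\|\psi\|_r^r$$
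are conserved. A solution is *bounded by $B$* if $\|\psi(t)\|_Q\le B$ on its time interval.

On $\mathbb R^d$ and on half-spaces we have
$$\|u\|_r\lesssim\|u\|^{1-2/q}\|u\|_{H^1}^{2/q}. \tag{2.1}$$
We also use the estimates
$$\|e^{it\Delta}\|_{L^{r'}\to L^r}\lesssim|t|^{-2/q},\qquad \|e^{it\Delta}f\|_{L^qL^r}\lesssim\|f\|, \tag{2.2}$$
and their inhomogeneous forms [3, Chapter 2].

### 2.2 Standing waves and linearization

Let $\omega>0$, and let $\phi\in Q\setminus\{0\}$ be a real solution of $H\phi+\omega\phi=|\phi|^{2\mu}\phi$. As is well known, $|\phi|\lesssim e^{-c|x|}$. Put
$$\operatorname{dist}(\psi)=\inf_\theta\|\psi-e^{i\theta}\phi\|_Q,$$
$$L_1=H+\omega-(2\mu+1)|\phi|^{2\mu},\qquad L_2=H+\omega-|\phi|^{2\mu}.$$
Both operators have essential spectrum $[\omega,\infty)$. Their forms are coercive up to a weakly continuous term.

A *growing mode* with rate $\lambda>0$ is a nonzero $Y=Y_1+iY_2\in Q$, with $Y_1,Y_2$ real, such that
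$$L_2Y_2=\lambda Y_1,\qquad L_1Y_1=-\lambda Y_2. \tag{2.3}$$

In Section 5 we assume the following.

**Hypothesis (S).**

1. $L_2\ge0$, and its kernel is spanned by $\phi$.
2. $L_1$ has trivial kernel, and $h:=L_1^{-1}\phi$ satisfies $(h,\phi)\ne0$.
3. The form of $L_1$ has Morse index one on $\phi^\perp$.

This is the basic unstable case $n-p=1$ of Grillakis, Shatah and Strauss [8].

### 2.3 Local conservation laws

Put $\rho=|\psi|^2$, $j=2\operatorname{Im}(\bar\psi\,\partial_1\psi)$ and $c_\mu=2\mu/(\mu+1)$. Let $a(t,x_1)$ be smooth, bounded with its derivatives, and zero for $x_1\le1$. The usual localized mass and virial identities read
$$\frac d{dt}\int a\rho=\int a_t\,\rho+\partial_1a\,j, \tag{2.4}$$
$$\frac d{dt}\int a j=\int a_t\,j+\partial_1a\,\big(4|\partial_1\psi|^2-c_\mu\rho^{\mu+1}\big)-\partial_1^3a\,\rho-2a\rho\,\partial_1V. \tag{2.5}$$

## 3. Transport of mass at positive speed

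This section contains two propositions. The first says that escape at positive speed is permanent and stable under perturbation.

**Proposition 3.1.** *Let $U$ be a solution on $[0,\infty)$, bounded by $B$, with $\int(x_1)_+|U(0)|^2<\infty$. Suppose that $\limsup_{t\to\infty}\int_{x_1>b_0t}|U(t)|^2>0$ for some $b_0>0$. Then there are $b,c,T>0$ and a neighbourhood $\mathcal U$ of $U(0)$ in $Q$ with the following property. Every solution $\psi$ on an interval $[0,t_*]$, bounded by $B$ and with $\psi(0)\in\mathcal U$, satisfies*
$$\int_{x_1>bt}|\psi(t)|^2\ge c\qquad\text{for }T\le t\le t_*.$$

For a bounded solution on $\mathbb R$, put
$$m(R,b)=\sup_{t\in\mathbb R}\int_{x_1>R+b|t|}|\psi(t)|^2.$$
We call the solution *quiet* if $m(R,b)=O(R^{-N})$ as $R\to\infty$, for all $b,N>0$.

**Proposition 3.2.** *Let $U$ be a bounded solution on $\mathbb R$ with $\|U(t)-e^{i\omega t}\phi\|_Q\lesssim e^{\lambda t}$ for $t\le0$, where $\lambda>0$. Then $\int(x_1)_+|U(0)|^2<\infty$. If moreover $\int_{x_1>bt}|U(t)|^2\to0$ as $t\to+\infty$ for every $b>0$, then $U$ is quiet.*

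Both rest on one functional. Let $\zeta$ be the multiple of $e^{-1/(1-y^2)}\mathbf 1_{|y|<1}$ with $\int\zeta^2=1$, and put
$$\Theta(y)=\int(y-z)_+\,\zeta(z)^2\,dz.$$
Then $\Theta''=\zeta^2$, $\Theta=y_+$ for $|y|\ge1$, and $y_+\le\Theta\le(y+1)_+$. Moreover $|\zeta'|\le C_N\zeta^{1-1/N}$ for every $N$.

Fix $b>0$, $x_0\ge0$ and a time origin $t_0$, and use $s=t-t_0$ as time variable. For $\beta\in[b,3b]$ put
$$\ell=\sqrt s,\qquad y=\frac{x_1-x_0-\beta s}{\ell},\qquad a_\beta=\ell\,\Theta(y).$$
For large $s$ these weights are supported in $\Pi_s=\{x_1>x_0+bs/2\}$.

Let $\psi$ be a solution bounded by $B$. If its first moment is finite, set $I_\beta(s)=\int a_\beta\rho$. In general, define $I_\beta(s)$, up to one additive constant, by
$$I_\beta-I_{2b}=\int(a_\beta-a_{2b})\rho,\qquad I_\beta'=\int\partial_sa_\beta\,\rho+\partial_1a_\beta\,j. \tag{3.1}$$
All weights in (3.1) are bounded at each time, and the two formulas are consistent by (2.4).

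Let $m\in(0,B^2]$ be a bound for $\int_{\Pi_s}\rho$ on the time interval considered. Define
$$\mathcal I(s)=\max_{b\le\beta\le3b}\Big[I_\beta(s)-\frac{4m}b\,s\,(\beta-2b)^2\Big],\qquad J(s)=\mathcal I(s+1)-\mathcal I(s). \tag{3.2}$$

**Lemma 3.3.** *There is $\sigma=\sigma(d,\mu)\in(0,\frac12]$ such that the following holds. For each $N\ge2$ there are $s_*$ and $C$, independent of $\psi,m,x_0,t_0$, such that for $s\ge s_*$ and $n\in\mathbb N$*
$$J(s+n)\ge J(s)-C\big(m\,s^{-\sigma}+s^{-N}\big), \tag{3.3}$$
$$J(s)\le C\sup_{s\le s'\le s+1}\Big(\int_{\Pi_{s'}}\rho(s')\Big)^{1/2}. \tag{3.4}$$

*Proof.* If $\beta$ is a maximizer at time $s+1$, then $J(s)\le I_\beta(s+1)-I_\beta(s)$. Thus (3.4) follows from (3.1). For (3.3), fix a large $s$ and a maximizer $\beta$ at time $s$.

*Step 1: the selected slab carries little mass.* Since $|I_\beta-I_{2b}|\le sm|\beta-2b|$, comparison with $2b$ gives $|\beta-2b|\le b/4$. We may therefore compare $\beta$ with $\beta\pm4/\sqrt s$. Adding the two inequalities gives
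$$\ell\int\big[\Theta(y+4)+\Theta(y-4)-2\Theta(y)\big]\rho\le128\,m/b.$$
The bracket is nonnegative, and it is at least $2$ for $|y|\le2$. Hence
$$\int_{|y|\le2}\rho(s)\lesssim m\,s^{-1/2}. \tag{3.5}$$

Take a time-independent cutoff that equals one on $\{|y(s)|\le3/2\}$, is supported in $\{|y(s)|\le2\}$, and has gradient $O(s^{-1/2})$. By (2.4), the mass under this cutoff remains $O(s^{-1/2})$ throughout $[s-1,s+1]$. During that time the moving slab $\{|y|\le1\}$ stays where the cutoff equals one. So (2.1) gives, for some $\sigma\in(0,\frac12]$,
$$\sup_{[s-1,s+1]}\|\psi\|_{L^r(|y|\le1)}^{2\mu}\lesssim s^{-\sigma}. \tag{3.6}$$

*Step 2: the second derivative.* Put $\tilde\beta=\beta+\ell'y$ and $D=2\partial_1\psi-i\tilde\beta\psi$. We have
$$\partial_1^2a_\beta=\frac{\zeta^2}{\ell},\qquad \partial_s\partial_1a_\beta=-\frac{\tilde\beta\zeta^2}{\ell},\qquad \partial_s^2a_\beta=\frac{\tilde\beta^2\zeta^2}{\ell}+\ell''(\Theta-y\Theta').$$
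Hence (2.4) and (2.5) give
$$I_\beta''=\frac1\ell\int\zeta^2\big(|D|^2-c_\mu\rho^{\mu+1}\big)+\int\Big[\ell''(\Theta-y\Theta')-\frac{\Theta''''}{\ell^{3}}-2\Theta'\partial_1V\Big]\rho. \tag{3.7}$$
The last integral is $O(ms^{-3/2}+e^{-cs})$.

*Step 3: the nonlinear term.* Let $0<\tau\le1$ and $\mathcal T=[s-\tau,s+\tau]$, and put $K=\int_{\mathcal T}\int\zeta^2|D|^2$. The function $v=\zeta(y)\psi$ solves
$$i\partial_sv+\Delta v=(V-|\psi|^{2\mu})v+\ell^{-1}\zeta'D+\ell^{-2}\zeta''\psi$$
on all of $\mathbb R^d$. The coefficient $|\psi|^{2\mu}$ is bounded in $L^\infty L^{r/(r-2)}$, and $q>2$. So the first term on the right is absorbed in the Strichartz estimates on a bounded number of subintervals.

Hölder's inequality gives $\int_{\mathcal T}\|\zeta'D\|^2\lesssim K^{1-1/N}$. Starting from time $s$ and using (3.5), we obtain
$$\|v\|_{L^2(\mathcal T;L^r)}^2\lesssim ms^{-1/2}+s^{-1}K^{1-1/N}\lesssim ms^{-1/2}+K+s^{-N}.$$
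Together with (3.6), this yields
$$\int_{\mathcal T}\int\zeta^2\rho^{\mu+1}\lesssim s^{-\sigma}\big(ms^{-1/2}+K+s^{-N}\big).$$
For large $s$, the term containing $K$ is absorbed by the positive term of (3.7). Therefore
$$I_\beta'(s+\tau)-I_\beta'(s-\tau)\ge-C\big(ms^{-1-\sigma}+s^{-N}\big).$$

*Step 4: conclusion.* The penalty in (3.2) is linear in $s$, so
$$J(s)-J(s-1)\ge I_\beta(s+1)+I_\beta(s-1)-2I_\beta(s)=\int_0^1\big[I_\beta'(s+\tau)-I_\beta'(s-\tau)\big]d\tau.$$
Summing over unit steps, with $N+1$ in place of $N$, gives (3.3). ∎

*Proof of Proposition 3.1.* Take $b=b_0/4$, $t_0=x_0=0$ and $m=B^2$. By (2.4), the first moment of $U$ stays finite. We have
$$\mathcal I(s)\ge I_{2b}(s)\ge2bs\int_{x_1>4bs}|U|^2,$$
and $I_{2b}$ is Lipschitz. Hence $\limsup_n\mathcal I(n)/n>0$ along the integers. So there is $c_1>0$ such that $J(n)\ge4c_1$ for arbitrarily large $n$. Fix such an $n$ for which the error in (3.3) is less than $c_1$.

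By (3.1) and continuous dependence, $J(n)\ge3c_1$ for every solution with data close to $U(0)$. For these solutions, (3.3) gives $J(n')\ge2c_1$ for all $n'\ge n$ with $n'+1\le t_*$.

By (3.4), for each large $t\le t_*$ there is $s\in[t-2,t]$ with $\int_{x_1>bs/2}\rho(s)\ge c$. Apply (2.4) with a cutoff rising from $0$ to $1$ on $[bt/4,bt/3]$. This gives $\int_{x_1>bt/4}\rho(t)\ge c-O(1/t)$, which is the claim. ∎

*Proof of Proposition 3.2.* Since $\phi$ is real, the current of $U$ satisfies $\|j(t)\|_{1}\lesssim e^{\lambda t}$ for $t\le0$. Integrate (2.4) from $-\infty$, using bounded smooth approximations of $(x_1-R)_+$. This gives
$$\int(x_1-R)_+|U(t)|^2\lesssim e^{-cR}+e^{\lambda t},\qquad t\le0,\ R\ge2, \tag{3.8}$$
and proves the first assertion.

Let $0<b\le1$ and let $R$ be large. We may assume $m(R,b)>0$. Use the functional with $2b$ in place of $b$, with $x_0=R$ and $t_0=-2R$, on $s\ge R$. There $s\ge|t|$, so we can take $m=m(R,b)$.

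For $s\in[R,R+1]$, (3.8) gives $\mathcal I(s)\lesssim e^{-cR}$. By (3.4) and the hypothesis, $\limsup_nJ(s+n)\le0$. Hence (3.3) gives $J(s)\le C(ms^{-\sigma}+s^{-N})$. Summing, we find
$$\mathcal I(s)\le C\big(ms^{1-\sigma}+R^{1-N}\big),\qquad s\ge R.$$
On the other hand,
$$\mathcal I(s)\ge I_{4b}(s)\ge bs\int_{x_1>R+5bs}|U|^2,\qquad R+5bs\le11R+5b|t|.$$
The remaining times $t\le-R$ are covered by (3.8). Therefore
$$m(11R,5b)\le C_{b,N}\big(R^{-\sigma}m(R,b)+R^{-N}\big)$$
for all large $R$. By induction on $n$, we get $m(R,b)=O(R^{-n\sigma})$ for every $n$ and every $b>0$. ∎

## 4. Radiation and rigidity

We now prove the two general results. The first requires no spectral hypothesis beyond the existence of the growing mode.

**Theorem 4.1 (Instability radiates).** *Let $Y$ be a growing mode with rate $\lambda$, and let $U$ be a bounded solution on $\mathbb R$. Suppose that, for some $\lambda_1>\lambda$,*
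$$\big\|e^{-i\omega t}U(t)-\phi-e^{\lambda t}Y\big\|_Q=O(e^{\lambda_1t})\qquad\text{as }t\to-\infty. \tag{4.1}$$
*Then for every unit vector $e$ there is $b>0$ such that*
$$\liminf_{t\to+\infty}\int_{x\cdot e>bt}|U(t)|^2>0.$$

**Theorem 4.2 (Rigidity of localized solutions).** *Let $\psi_1,\psi_2$ be bounded solutions on $\mathbb R$ with $|\psi_j(t,x)|\lesssim e^{-c|x|}$, uniformly in $t$. If $\|\psi_1(t)-\psi_2(t)\|_Q=O(e^{\lambda t})$ as $t\to-\infty$ for some $\lambda>0$, then $\psi_1=\psi_2$.*

Thus a family of exponentially localized solutions, whether periodic in time or not, contains no horseshoe.

The proofs use three lemmas. For $k=\xi+i\eta$ put
$$e_k=e^{ikx_1-ik^2t},\qquad\text{so that}\qquad|e_k|^{-1}=e^{\eta(x_1-2\xi t)}.$$

**Lemma 4.3.** *There is $c_0>0$ with the following property. Let $z\in C(\mathbb R;L^2)\cap L^qL^r$ solve*
$$i\partial_tz+\Delta z=Wz+F,$$
*where $W$ is complex valued, with norm at most $c_0$ in $L^{q/(q-2)}L^{r/(r-2)}$. Suppose that $\|z(t)\|\to0$ as $t\to\pm\infty$. Let $\mathcal P=[\xi_1,\xi_2]+i[0,\eta_0]$ with $\xi_1<\xi_2$, and suppose that $\sup_{k\in\mathcal P}|F/e_k|\in L^1L^2$. Then $z/e_k\in L^\infty L^2$ for every $k\in\mathcal P$.*

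*Proof.* Let $p$ be the variable dual to $x$. For $\eta\ge0$ and $\tau\ne0$, let $T_k(\tau)$ be the Fourier multiplier
$$-i\operatorname{sgn}(\tau)\,\mathbf 1_{\{\tau p_1<0\}}\,e^{-2ik\tau p_1}.$$
Up to a unimodular factor, it is a Riesz projection in $x_1$, followed by a translation and by convolution with a Poisson kernel. So it and its adjoint are bounded on $L^2$ and on $L^r$, uniformly in $k$ and $\tau$. It is strongly continuous in $k$ for $\eta\ge0$, and holomorphic for $\eta>0$. Put
$$G_kf(t)=\int_{\mathbb R}T_k(t-t')\,e^{i(t-t')\Delta}f(t')\,dt'.$$
The kernel and its adjoint obey both estimates in (2.2). By the Hardy–Littlewood–Sobolev inequality, Minkowski's inequality and duality,
$$G_k:\ L^{q'}L^{r'}+L^1L^2\longrightarrow L^qL^r\cap L^\infty L^2$$
is bounded, uniformly in $k$. By dominated convergence and Morera's theorem, $k\mapsto G_kf\in L^qL^r$ is continuous for $\eta\ge0$ and holomorphic for $\eta>0$.

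For small $c_0$, the equation
$$u_k=G_k(Wu_k+F/e_k) \tag{4.2}$$
has a unique solution in $L^qL^r$, given by a Neumann series that converges uniformly on $\mathcal P$. Hence $u_k$ is continuous on $\mathcal P$ and holomorphic in its interior. By (4.2), it also belongs to $L^\infty L^2$.

Let $k$ be real. Then $u=z/e_k$ solves
$$i\partial_tu+\Delta u+2ik\,\partial_1u=Wu+F/e_k,$$
and it tends to zero in $L^2$ as $t\to\pm\infty$. Write Duhamel's formula from $-\infty$ for the frequencies $p_1<0$, and from $+\infty$ for $p_1>0$. The sum of the two formulas is (4.2). So $e_ku_k=z$ for real $k\in\mathcal P$.

For a test function $\chi$, the function $k\mapsto\iint(e_ku_k-z)\chi$ is continuous on $\mathcal P$, holomorphic inside, and zero on the bottom side. By Schwarz reflection it vanishes identically. Thus $z/e_k=u_k$ on all of $\mathcal P$. ∎

**Lemma 4.4.** *Let $\psi_1,\psi_2$ be quiet solutions, and suppose that $w=\psi_1-\psi_2$ satisfies $\|w(t)\|_Q\lesssim e^{\lambda t}$ for $t\le0$, where $\lambda>0$. Then, for every $N$,*
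$$\sup_{t\in\mathbb R}\ e^{-\lambda t/2}\,\|e^{Nx_1}w(t)\|_{L^2(x_1>0)}<\infty. \tag{4.3}$$

*Proof.* Fix $0<b\le1$ and a large $R$. Let $\chi$ be smooth, with $\chi=0$ on $(-\infty,0]$ and $\chi=1$ on $[1,\infty)$. Put $z=\chi(x_1-R-b|t|)\,w$. Then $i\partial_tz+\Delta z=Wz+F$, where
$$F=2\chi'\,\partial_1w+\big(\chi''-ib\operatorname{sgn}(t)\chi'\big)w,$$
$$W=\Big(V-\frac{|\psi_1|^{2\mu}\psi_1-|\psi_2|^{2\mu}\psi_2}{w}\Big)\mathbf 1_{\{x_1>R+b|t|\}}.$$
The quotient is set equal to zero where $w=0$. It is bounded by $C(|\psi_1|^{2\mu}+|\psi_2|^{2\mu})$.

By quietness and (2.1), the $L^2$ and $L^r$ norms of $\psi_j(t)$ on $\{x_1>(R+b|t|)/2\}$ decay faster than any power of $R+b|t|$. Hence $z\in L^qL^r$, and $\|z(t)\|\to0$ as $t\to\pm\infty$. For large $R$, the potential $W$ is as small as Lemma 4.3 requires.

For $t\le0$ we have $\|F(t)\|\lesssim e^{\lambda t}$. For $t\in[n,n+1]$ with $n\ge0$, apply (2.5) to $\psi_j$ with a bounded nondecreasing weight $a(x_1)$. Choose it to vanish for $x_1\le R+bn-1$, with $a'\ge1$ on $[R+bn,R+bn+2]$. After integration over $[n,n+1]$, every term other than $4\iint a'|\partial_1\psi_j|^2$ decays faster than any power of $n$. So this term does too, and $\int_0^\infty\|F(t)\|\,dt<\infty$.

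Now take $\mathcal P=[b/2,b]+i[0,\lambda/(4b)]$. On the support of $F$ we have $x_1\le R+1+b|t|$. There, uniformly for $k\in\mathcal P$,
$$|e_k|^{-1}\lesssim1\quad(t\ge0),\qquad |e_k|^{-1}\lesssim e^{3\lambda|t|/4}\quad(t\le0).$$
So Lemma 4.3 applies. At $k=b+i\eta$ with $\eta=\lambda/(4b)$, it says that $e^{\eta x_1-\lambda t/2}z$ is bounded in $L^2$.

On the remaining region $0<x_1<R+1+b|t|$, the norm of $e^{\eta x_1-\lambda t/2}w(t)$ is at most
$$Ce^{\lambda|t|/4-\lambda t/2}\min(1,e^{\lambda t})\le C.$$
This proves (4.3) with $N=\lambda/(4b)$, and $b$ can be taken arbitrarily small. ∎

The last lemma is an elementary Carleman argument.

**Lemma 4.5.** *Let $P$ be a Fourier multiplier with real polynomial symbol on $L^2(\mathbb R^n)$, $n\ge0$, and let $\vartheta>0$. Let $Z\in H^1_{\rm loc}((a,\infty);L^2(\mathbb R^n))$ satisfy $e^{Nx}Z\in L^2((a,\infty)\times\mathbb R^n)$ for every $N$. Suppose that, in distributions,*
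$$Z''=(P-i\vartheta)Z+f,\qquad\|f(x)\|\le g(x)\|Z(x)\|,\qquad g\in L^1\cap L^\infty(a,\infty).$$
*Then $Z=0$.*

*Proof.* Otherwise, let $x_*\in(a,\infty]$ be the supremum of the support of $Z$. Choose $a<a_1<a_2<x_*$ with $\int_{a_1}^{x_*}g\le\sqrt\vartheta/2$. Let $\chi$ rise from $0$ to $1$ on $[a_1,a_2]$, and put $z=\chi Z$. Then
$$z''-(P-i\vartheta)z=\Phi:=\chi f+2\chi'Z'+\chi''Z.$$
After Fourier transform in $\mathbb R^n$ this becomes $\hat z''-\kappa^2\hat z=\hat\Phi$, with $\operatorname{Re}\kappa>0$ and $|\kappa|\ge\sqrt\vartheta$. Since $\hat z$ vanishes on the left and decays faster than any exponential on the right, both of the following formulas hold:
$$\hat z(x)=-\int\frac{e^{-\kappa|x-x'|}}{2\kappa}\hat\Phi(x')\,dx'=\int_x^\infty\frac{\sinh\kappa(x'-x)}{\kappa}\hat\Phi(x')\,dx'.$$
Use the first when $\operatorname{Re}\kappa\ge N$, and the second otherwise. Minkowski's inequality then gives
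$$\sup_xe^{Nx}\|z(x)\|\le\vartheta^{-1/2}\int e^{Nx}\|\Phi(x)\|\,dx<\infty.$$
The contribution of $\chi f$ is at most half of the left side. Hence $\sup_xe^{Nx}\|z(x)\|\le Ce^{Na_2}$, with $C$ independent of $N$. Letting $N\to\infty$ gives $Z=0$ for $x>a_2$, a contradiction. ∎

*Proof of Theorem 4.1.* After a rotation or reflection, $e$ is the first coordinate vector. By Propositions 3.1 and 3.2, it suffices to exclude that $U$ is quiet.

Suppose that it is. The standing wave is quiet too, so (4.3) holds for $w=U-e^{i\omega t}\phi$. For every $\theta>0$ it follows that $\|w(t)\|_{L^2(x_1>\theta|t|)}=O(e^{\lambda_1t})$ as $t\to-\infty$. By (4.1),
$$\|Y\|_{L^2(x_1>\theta|t|)}=O(e^{-(\lambda_1-\lambda)|t|}).$$
Since $\theta$ is arbitrary, $e^{Nx_1}Y\in L^2(x_1>0)$ for every $N$.

Away from the point interaction, (2.3) gives
$$\partial_1^2Y=(-\Delta'+\omega-i\lambda)Y+O(e^{-c|x_1|}|Y|).$$
In setting (B), Lemma 4.5 applies with every $a\in\mathbb R$, so $Y=0$. In setting (A), it gives $Y=0$ on $x>0$. Then (1.2) gives $Y(0-)=Y'(0-)=0$, and again $Y=0$. This contradicts $Y\ne0$. ∎

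*Proof of Theorem 4.2.* Both solutions are quiet. Put $Z=e^{-\lambda t/2}(\psi_1-\psi_2)$, so that $\|Z(t)\|_Q\lesssim e^{-\lambda|t|/2}$. By (4.3) and the Cauchy–Schwarz inequality, $e^{Nx_1}Z$ is square integrable in $(t,x)$ on $\{x_1>0\}$ for every $N$. Moreover
$$\partial_1^2Z=(-i\partial_t-\Delta'-i\lambda/2)Z+O(e^{-c|x_1|}|Z|).$$
Apply Lemma 4.5 with transversal variables $(t,x')$. In setting (B) it gives $Z=0$ everywhere. In setting (A) it gives $Z=0$ for $x>0$, and the other half-line follows by reflection. ∎

## 5. The one-pass theorem

In this section $\phi$ satisfies Hypothesis (S).

**Theorem 5.1 (One pass).** *There is $\varepsilon_0>0$ such that, for every $\varepsilon\in(0,\varepsilon_0]$ and $B>0$, there are $\varepsilon'\in(0,\varepsilon)$ and $b,c,T>0$ with the following property. Let $\psi$ be a solution on $[t_1,t_3]$, bounded by $B$, with $\operatorname{dist}(\psi(t_1))<\varepsilon'$. Suppose that $\operatorname{dist}(\psi(t))$ reaches $\varepsilon$, for the first time at $t_2$. Then:*

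*(a) $\operatorname{dist}(\psi(t))\ge\varepsilon'$ for $t_2\le t\le t_3$;*

*(b) $\int_{x_1>b(t-t_2)}|\psi(t)|^2\ge c$ for $t_2+T\le t\le t_3$.*

We first describe the flow near the standing wave, following the ejection analysis of [17]. Only the Hölder continuity of the derivative of the nonlinearity is used. Put $\nu=\min(2\mu,1)$.

**Lemma 5.2.** *There is a growing mode with $(Y_1,Y_2)=1$ and $(Y_1,\phi)=(Y_2,h)=0$. If $g=g_1+ig_2\in Q$ satisfies $(g_1,Y_2)=(g_2,Y_1)=(g_2,h)=0$, then*
$$\langle L_1g_1,g_1\rangle+\langle L_2g_2,g_2\rangle\ge c\|g\|_Q^2-C(g_1,\phi)^2. \tag{5.1}$$

*Proof.* Minimize $\langle L_1f,f\rangle$ over real $f\in Q\cap\phi^\perp$ with $(L_2^{-1}f,f)=1$. On this set $\|f\|^2\le\langle L_2f,f\rangle^{1/2}\lesssim\|f\|_Q$, so minimizing sequences are bounded. The infimum is negative by (S); call it $-\lambda^2$. By weak lower semicontinuity it is attained, at some $Y_1$.

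The Euler–Lagrange equation says that $L_1Y_1+\lambda^2L_2^{-1}Y_1$ is a multiple of $\phi$. So $Y_2=-L_1Y_1/\lambda$ satisfies (2.3). Also $(Y_1,Y_2)>0$, and we normalize it to one. Next, $(Y_2,h)=-(Y_1,\phi)/\lambda=0$.

Since $(h,\phi)\ne0$, the form of $L_1$ is nondegenerate on $\phi^\perp$. It has index one there, and it is negative on $Y_1$. It is therefore positive, hence coercive, on the $L_1$-orthogonal complement of $Y_1$ in $\phi^\perp$, which is $\{\phi,Y_2\}^\perp$. Likewise $L_2$ is coercive on $h^\perp$, because its kernel is transversal to $h^\perp$. These two facts give (5.1). ∎

Let $Y^\pm=Y_1\pm iY_2$. A solution with $\operatorname{dist}(\psi)\le\varepsilon_0$ can be written
$$\psi=e^{i\theta}(\phi+v),\qquad v=v_1+iv_2=\alpha_+Y^++\alpha_-Y^-+g.$$
Here $\theta$ is fixed by $(v_2,h)=0$, and $2\alpha_\pm=(v_1,Y_2)\pm(v_2,Y_1)$. Then $\|v\|_Q$ is comparable with $\operatorname{dist}(\psi)$, and $g$ satisfies the conditions of Lemma 5.2.

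With $S=E+\omega M/2$, the quantity
$$\Lambda=|M(\psi)-M(\phi)|+|S(\psi)-S(\phi)|$$
is conserved, and $\Lambda\lesssim\operatorname{dist}(\psi)$. Expanding $M$ gives $(v_1,\phi)=O(\Lambda+\|v\|^2)$.

The equation for $v$ is
$$i\partial_tv=L_1v_1+iL_2v_2+(\dot\theta-\omega)(\phi+v)+O(\|v\|_Q^{1+\nu}),$$
with remainder measured in $L^{r'}$. Pair its real part with $h$ and $Y_1$, and its imaginary part with $Y_2$. This gives
$$|\dot\theta-\omega|\lesssim\Lambda+\|v\|_Q^{1+\nu},\qquad|\dot\alpha_\pm\mp\lambda\alpha_\pm|\lesssim\Lambda\|v\|_Q+\|v\|_Q^{1+\nu}. \tag{5.2}$$
The action expands as
$$S(\psi)-S(\phi)=-2\lambda\alpha_+\alpha_-+\tfrac12\langle L_1g_1,g_1\rangle+\tfrac12\langle L_2g_2,g_2\rangle+O(\|v\|_Q^{2+\nu}).$$
So (5.1) yields
$$\|g\|_Q^2\lesssim|\alpha_+\alpha_-|+\Lambda+\|v\|_Q^{2+\nu},\qquad\|v\|_Q\lesssim n:=|\alpha_+|+|\alpha_-|+\Lambda^{1/2}. \tag{5.3}$$
In particular,
$$|\dot\alpha_\pm\mp\lambda\alpha_\pm|\lesssim\varepsilon_0^{\nu}\,n. \tag{5.4}$$

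**Lemma 5.3.** *Put $\lambda_0=\lambda/(1+\nu/2)$, and let $\varepsilon_0$ be small enough.*

*(i) If $\operatorname{dist}(\psi(t))\le\varepsilon_0$ on $[t_1,t_2]$, then on that interval*
$$\operatorname{dist}(\psi(t))\lesssim e^{-\lambda_0(t_2-t)}+\operatorname{dist}(\psi(t_1))^{1/2}.$$

*(ii) Suppose that $\operatorname{dist}(U(t))\le\min(\varepsilon_0,Ce^{\lambda_0t})$ for $t\le0$, and that $\operatorname{dist}(U(0))\ne0$. Then, after multiplication by a constant phase, $U$ satisfies (4.1) with a nonzero real multiple of $Y^+$.*

*Proof.* (i) Call the right side $\mathcal H(t)$. It satisfies $\mathcal H(t')\le e^{\lambda_0|t-t'|}\mathcal H(t)$. Integrate (5.4) from $t_2$ for $\alpha_+$, and from $t_1$ for $\alpha_-$. This gives
$$n(t)\le C\mathcal H(t)+C\varepsilon_0^\nu\int_{t_1}^{t_2}e^{-\lambda|t-t'|}n(t')\,dt'.$$
Since $\lambda_0<\lambda$, the ratio $n/\mathcal H$ is bounded by a fixed constant once $\varepsilon_0$ is small.

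(ii) Letting $t\to-\infty$ shows that $\Lambda=0$. Since $(1+\nu)\lambda_0>\lambda$, we can integrate (5.2) from $-\infty$. For some $A_0\in\mathbb R$,
$$|\alpha_+(t)-A_0e^{\lambda t}|+|\alpha_-(t)|\lesssim\int_{-\infty}^te^{\lambda(t-t')}n(t')^{1+\nu}\,dt'.$$
Hence $n\lesssim e^{\lambda t}$, and the right side is $O(e^{(1+\nu)\lambda t})$.

If $A_0=0$, then $n_*(t)=\sup_{t'\le t}e^{-\lambda t'}n(t')$ satisfies $n_*\lesssim e^{\nu\lambda t}n_*^{1+\nu}$. So $n_*$ vanishes for very negative $t$. Then $U$ is the standing wave, which is excluded. Thus $A_0\ne0$.

Finally, (5.3) gives $\|g\|_Q\lesssim e^{(1+\nu/2)\lambda t}$, and (5.2) gives $\theta=\omega t+\theta_0+O(e^{(1+\nu)\lambda t})$. This is (4.1) with $\lambda_1=(1+\nu/2)\lambda$. ∎

*Proof of Theorem 5.1.* Suppose the statement fails for some $\varepsilon$ and $B$. Taking $\varepsilon'=b=c=1/n$ and $T=n$, we obtain solutions $\psi_n$, translated so that $t_2=0$, and times $t_{1,n}<0\le\tau_n$. Each $\psi_n$ is bounded by $B$ on $[t_{1,n},\tau_n]$, and
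$$\operatorname{dist}(\psi_n(t_{1,n}))<1/n,\qquad\operatorname{dist}(\psi_n(0))=\varepsilon.$$
Moreover one of the following holds:

- $\operatorname{dist}(\psi_n(\tau_n))<1/n$;
- $\tau_n\ge n$ and $\int_{x_1>\tau_n/n}|\psi_n(\tau_n)|^2<1/n$.

Continuous dependence near the standing wave forces $t_{1,n}\to-\infty$ and $\tau_n\to+\infty$. In either case, therefore,
$$\int_{x_1>b\tau_n}|\psi_n(\tau_n)|^2\longrightarrow0\qquad\text{for every }b>0. \tag{5.5}$$

A subsequence converges weakly, at each time, to a solution $U$ on $\mathbb R$ bounded by $B$. By Lemma 5.3(i), $\operatorname{dist}(U(t))\le\min(\varepsilon,Ce^{\lambda_0t})$ for $t\le0$. Letting $t\to-\infty$, we find
$$M(U)=M(\phi)=\lim M(\psi_n),\qquad E(U)=E(\phi)=\lim E(\psi_n).$$
The first identity upgrades the convergence to strong convergence in $L^2$, and hence in $L^r$. The second then gives $\psi_n(0)\to U(0)$ in $Q$. In particular $\operatorname{dist}(U(0))=\varepsilon$.

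By Lemma 5.3(ii) and Theorem 4.1, $U$ radiates in the direction $x_1$. Its first moment is finite by Proposition 3.2. Proposition 3.1 then provides $b,c>0$ with $\int_{x_1>b\tau_n}|\psi_n(\tau_n)|^2\ge c$ for all large $n$. This contradicts (5.5). ∎

**Remark 5.4.** Hypothesis (S) holds for the symmetric state of a double well just beyond a nondegenerate pitchfork, when its mass increases with the frequency [13, 18]. So, for exponentially decaying wells, the homoclinic loops of the reduced model do not persist in (1.1). It also holds for the unstable asymmetric δ′ ground states with $\mu>2$ and large $\omega$, by [1, Propositions 6.1, 6.4 and 6.5].

## 6. Dynamics beyond the bifurcation: irreversible symmetry breaking

We return to setting (A), with $0<\mu<2$ and $\omega>\omega^*$. All solutions are now global, with a bound depending only on $M$ and on an upper bound for $E$. Let $\phi=\phi_\omega$ be the odd state
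$$\phi_\omega(x)=\operatorname{sgn}(x)\,\big((\mu+1)\omega\big)^{\frac1{2\mu}}\operatorname{sech}^{\frac1\mu}\!\big(\mu\sqrt\omega\,(|x|+\bar x)\big),\qquad \tanh(\mu\sqrt\omega\,\bar x)=\tau_\omega:=\frac2{\gamma\sqrt\omega}.$$
We measure asymmetry by
$$A(\psi)=|\psi(0+)|^2-|\psi(0-)|^2.$$

**Theorem 6.1.** *For every small enough $\varepsilon>0$ there are $\varepsilon_1,b,c>0$ such that the following holds for solutions with*
$$|M(\psi)-M(\phi)|<\varepsilon_1,\qquad E(\psi)<E(\phi)+\varepsilon_1. \tag{6.1}$$

1. *There is a single time interval, possibly empty or unbounded, on which $\operatorname{dist}(\psi(t))<\varepsilon$, and outside which $|A(\psi(t))|\ge c$. In particular, $A$ has constant sign before that interval and constant sign after it.*

2. *If also $\operatorname{dist}(\psi(0))<\varepsilon_1$, then exactly one of the following occurs:*
   - *(N) $\operatorname{dist}(\psi(t))\le\varepsilon$ for all $t\ge0$;*
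   - *(R) $\operatorname{dist}(\psi(t_*))>\varepsilon$ for some $t_*>0$, and $A(\psi(t))\ge c$ for all $t\ge t_*$;*
   - *(L) the same as (R), with $A(\psi(t))\le-c$.*

   *In cases (R) and (L), each of the regions $\pm x>bt$ contains mass at least $c$ for all large $t$.*

3. *The data of type (R) and those of type (L) form open sets. The same classification holds for $t\le0$, and all nine combinations of past and future occur in every neighbourhood of $\phi$.*

We need two lemmas. The spectral information in the first is essentially contained in [1, Propositions 6.1 and 6.3]. We give a short proof that also records parity.

**Lemma 6.2.** *The odd state satisfies (S), and the mode of Lemma 5.2 is even.*

*Proof.* On even and odd functions, $L_1$ and $L_2$ reduce to operators on $(0,\infty)$ with boundary condition $f'(0)=\kappa f(0)$. Here $\kappa=0$ in the even case and $\kappa=-2/\gamma$ in the odd case. If $u>0$ is a decaying solution of $Lu=0$ on the half-line, then
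$$\langle Lf,f\rangle=\int_0^\infty u^2\big|(f/u)'\big|^2+\Big(\kappa-\frac{u'(0)}{u(0)}\Big)|f(0)|^2. \tag{6.2}$$
For $L_2$ take $u=\phi$, for which $u'(0)/u(0)=-2/\gamma$. This gives the first condition in (S).

For $L_1$ take $u=-\phi'$. Then
$$\frac{u'(0)}{u(0)}=\frac{\sqrt\omega}{\tau_\omega}\big(\mu-(\mu+1)\tau_\omega^2\big)>0,$$
because $\omega>\omega^*$. By (6.2), $L_1$ has exactly one negative eigenvalue in each parity class. Its kernel is trivial, since $u$ satisfies neither boundary condition.

Next, $h=-\partial_\omega\phi_\omega$ is odd, and
$$M(\phi_\omega)=\frac2\mu(\mu+1)^{1/\mu}\,\omega^{\frac1\mu-\frac12}\int_{\tau_\omega}^1(1-\tau^2)^{\frac1\mu-1}\,d\tau$$
has positive derivative for $\mu<2$. So $\langle L_1h,h\rangle=(h,\phi)<0$, and $L_1$ is positive on odd functions orthogonal to $\phi$. This proves (S).

An odd component would strictly increase the negative quotient minimized in Lemma 5.2. Hence $Y_1$ is even, and so is $Y_2$. ∎

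The second lemma shows that, at this energy, a solution can change side only near the odd state.

**Lemma 6.3.** *If $M(\psi_n)\to M(\phi)$, $\limsup E(\psi_n)\le E(\phi)$ and $A(\psi_n)\to0$, then $\operatorname{dist}(\psi_n)\to0$.*

*Proof.* The sequence is bounded in $Q$. After changing it by $o(1)$ in $Q$, we may assume $A(\psi_n)=0$ and $M(\psi_n)=M(\phi)$.

Whenever $A(\psi)=0$, the function $|\psi|$ belongs to $H^1(\mathbb R)$, and
$$E(\psi)\ge E_\delta(|\psi|),\qquad E_\delta(u):=\tfrac12\|u'\|^2-\tfrac2\gamma|u(0)|^2-\tfrac1r\|u\|_r^r. \tag{6.3}$$
Equality holds for $\psi=\phi$. We use the following result of Adami, Noja and Visciglia [2, Corollary 2.1]. For $0<\mu<2$, minimizing sequences for $E_\delta$ at mass $M(\phi)$ are precompact in $H^1(\mathbb R)$, and the minimizers are the functions $e^{i\theta}|\phi|$.

It follows that $|\psi_n|\to|\phi|$ in $H^1$. Along a subsequence, $\psi_n$ converges weakly in $Q$, and strongly in $L^2\cap L^r$, to some $\psi$ with $|\psi|=|\phi|$. Since $E(\psi)\le E(\phi)$, equality holds in (6.3). So $\psi$ has constant phase on each half-line, and the two phases are opposite. Thus $\psi=e^{i\theta}\phi$. Convergence of the energies makes the convergence strong in $Q$. ∎

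*Proof of Theorem 6.1.* Solutions satisfying (6.1) with $\varepsilon_1\le1$ share a bound $B$. Let $\varepsilon'$ be given by Theorem 5.1. By Lemma 6.3, we can choose $\varepsilon_1\le\varepsilon'$ and $c>0$ so that, under (6.1),
$$\operatorname{dist}(\psi)\ge\varepsilon'\quad\Longrightarrow\quad|A(\psi)|\ge c.$$

For point 1, take the convex hull of $\{t:\operatorname{dist}(\psi(t))<\varepsilon'\}$. By Theorem 5.1(a), the distance is less than $\varepsilon$ on it.

For point 2, once the distance has reached $\varepsilon$ it stays at least $\varepsilon'$. So $|A|\ge c$ from then on, and its sign cannot change. The mass bound follows from Theorem 5.1(b), applied to $\psi$ and to $-\psi(t,-x)$, after decreasing $b$ and $c$.

The type of a solution that leaves is thus the sign of $A$ at any positive time when the distance exceeds $\varepsilon$. Continuous dependence shows that (R) and (L) are open conditions.

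It remains to realize the nine combinations. For small $s>0$, consider the data
$$\phi+\alpha_+Y^++\alpha_-Y^-,\qquad\max(|\alpha_+|,|\alpha_-|)=s,$$
which form the boundary of a square. They have $\Lambda\lesssim s^2$, since $(Y_1,\phi)=0$.

In the region $|\alpha_+|\ge\max(s,|\alpha_-|)$, the error in (5.4) is at most $\lambda|\alpha_+|/2$, provided $\varepsilon_0$ is small. So, while the distance is at most $\varepsilon$, this region is forward invariant and $|\alpha_+|$ grows exponentially in it. Hence no point on the sides $\alpha_+=\pm s$ has future type (N).

By openness and connectedness, each of these two sides has a single future type. The symmetry $\psi(x)\mapsto-\psi(-x)$ changes the signs of $\alpha_\pm$ and of $A$, so the two types are opposite. Complex conjugation reverses time and exchanges $\alpha_+$ with $\alpha_-$. Therefore the sides $\alpha_-=\pm s$ have opposite past types.

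The four corners realize the four combinations of (R) and (L). Each side joins two corners of opposite types in the other time direction, so it contains a point of type (N) in that direction. This gives four more combinations, and $\phi$ itself gives the ninth. ∎

Several questions remain open. We have not proved that solutions of type (R) or (L) converge locally to an asymmetric ground state; that would require excluding breathers confined to one side. Nor do we exclude persistent tunnelling at energies well above that of the odd state. Finally, the constants in Theorems 5.1 and 6.1 come from compactness, and the proof does not estimate the radiated mass as $\omega\downarrow\omega^*$.

## References

[1] R. Adami, D. Noja, *Stability and symmetry-breaking bifurcation for the ground states of a NLS with a δ′ interaction*, Comm. Math. Phys. 318 (2013); arXiv:1112.1318.

[2] R. Adami, D. Noja, N. Visciglia, *Constrained energy minimization and ground states for NLS with point defects*, Discrete Contin. Dyn. Syst. B 18 (2013); arXiv:1204.6344.

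[3] T. Cazenave, *Semilinear Schrödinger Equations*, Courant Lecture Notes 10, AMS (2003).

[4] M. Curran, R. Marangell, J. L. Marzuola, Y. Muda, H. Susanto, *Coupled-mode reductions in the cubic-quintic NLS with a double-well potential*, arXiv:2612.01005.

[5] A. S. Fokas, M. J. Ablowitz, *On the inverse scattering of the time-dependent Schrödinger equation and the associated Kadomtsev–Petviashvili (I) equation*, Stud. Appl. Math. 69 (1983).

[6] R. H. Goodman, J. L. Marzuola, M. I. Weinstein, *Self-trapping and Josephson tunneling solutions to the nonlinear Schrödinger/Gross–Pitaevskii equation*, Discrete Contin. Dyn. Syst. 35 (2015); arXiv:1311.6715.

[7] G. M. Graf, *Asymptotic completeness for N-body short-range quantum systems: a new proof*, Comm. Math. Phys. 132 (1990).

[8] M. Grillakis, J. Shatah, W. Strauss, *Stability theory of solitary waves in the presence of symmetry, II*, J. Funct. Anal. 94 (1990).

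[9] Z. Guo, K. Nakanishi, *Global dynamics above the ground state energy for the 3D Zakharov system*, arXiv:2608.14993.

[10] A. D. Ionescu, C. E. Kenig, *$L^p$ Carleman inequalities and uniqueness of solutions of nonlinear Schrödinger equations*, Acta Math. 193 (2004).

[11] C. E. Kenig, G. Ponce, L. Vega, *On unique continuation for nonlinear Schrödinger equations*, Comm. Pure Appl. Math. 56 (2003).

[12] L. A. Khalfin, *Contribution to the decay theory of a quasi-stationary state*, Sov. Phys. JETP 6 (1958).

[13] E. Kirr, P. G. Kevrekidis, D. E. Pelinovsky, *Symmetry-breaking bifurcation in the nonlinear Schrödinger equation with symmetric potentials*, Comm. Math. Phys. 308 (2011).

[14] J. L. Marzuola, M. I. Weinstein, *Long time dynamics near the symmetry breaking bifurcation for nonlinear Schrödinger/Gross–Pitaevskii equations*, Discrete Contin. Dyn. Syst. 28 (2010); arXiv:0912.1706.

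[15] K. Nakanishi, *Energy scattering for nonlinear Klein–Gordon and Schrödinger equations in spatial dimensions 1 and 2*, J. Funct. Anal. 169 (1999).

[16] K. Nakanishi, *Global dynamics above the first excited energy for the nonlinear Schrödinger equation with a potential*, Comm. Math. Phys. 354 (2017); arXiv:1603.02361.

[17] K. Nakanishi, W. Schlag, *Global dynamics above the ground state energy for the cubic NLS equation in 3D*, Calc. Var. Partial Differential Equations 44 (2012); arXiv:1007.4025.

[18] D. E. Pelinovsky, T. Phan, *Normal form for the symmetry-breaking bifurcation in the nonlinear Schrödinger equation*, J. Differential Equations 253 (2012); arXiv:1101.5402.

[19] B. Yang, *Finite-time blowup for the 3D focusing cubic nonlinear Schrödinger equation*, arXiv:2611.40675.
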